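\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\newtheorem{fact}[lemma]{Fact}
\theoremstyle{remark}
\newtheorem*{rmks}{Remarks}
\numberwithin{equation}{section}

\newcommand{\R}{\mathcal R}
\newcommand{\N}{\mathcal N}
\newcommand{\Pf}{\mathcal P}
\newcommand{\RR}{\mathbb R}
\newcommand{\UU}{\mathbb U}
\newcommand{\dd}{\mathrm d}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\bd}{bd}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\red}{red}

\title[Limits of Rolle leaves and model completeness]{Limits of Rolle leaves and model completeness of the pfaffian closure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For an arbitrary o-minimal expansion $\R$ of the real field, we show that the pfaffian closure of $\R$ defines all Hausdorff limits of Rolle leaves and is model complete in the language of nested Rolle leaves over $\R$. Lion and Speissegger proved both statements assuming analytic cell decomposition and left the general case open. We also show that the Rolle leaves of a semialgebraic nested distribution need not lie in any family definable in the pfaffian closure of the real field.
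\end{abstract}

\maketitle

\section*{Introduction}

Throughout, $\R$ is an arbitrary o-minimal expansion of the real field, $\Pf(\R)$ is its pfaffian closure \cite{S}, and $\N(\R)$ is the expansion of $\R$ by all nested Rolle leaves over $\R$. The terminology is recalled in Section \ref{defs}.

Hausdorff limits of the members of a definable family are definable \cite{MS,D2,LS04}. Lion and Speissegger \cite{LS11} studied the limits that arise when a Rolle leaf varies along with the parameters. These \emph{$T^\infty$-limits} go back to Lion and Rolin \cite{LR}, and they generate an o-minimal expansion $T^\infty(\R)$ of $\N(\R)$. The main result of \cite{LS11} is that they are definable in $\Pf(\R)$, provided $\R$ admits analytic cell decomposition. This hypothesis is inherited from the theorem of the complement in \cite{LS10}, whose proof uses Haefliger's theorem on analytic foliations; see \cite{LS09} for a definable substitute in codimension one. Both \cite{LS10} and \cite{LS11} leave the general case open, and we settle it here.

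Our first theorem removes the hypothesis and allows any first-order construction to be applied to the leaves before passing to the limit.

\begin{thmA}
Let $d^1,\dots,d^p$ be nested distributions definable in $\Pf(\R)$, and let $\varphi(x,y)$ be a formula in the language of $\Pf(\R)$ with $p$ additional predicates. For each $\iota\in\mathbb N$, choose a parameter $c_\iota$, interpret the predicates as Rolle leaves of $d^1,\dots,d^p$ depending arbitrarily on $\iota$, and let $X_\iota\subseteq\RR^n$ be the set defined by $\varphi(x,c_\iota)$.
\begin{enumerate}
\item If the $X_\iota$ are uniformly bounded and have Hausdorff limit $K$, then $K$ is definable in $\Pf(\R)$ and $\dim K\le\liminf\dim X_\iota$.
\item If the characteristic functions of the $X_\iota$ converge pointwise to that of a set $X$, then $X$ is definable in $\Pf(\R)$.
\end{enumerate}
\end{thmA}

It remains to compare $\Pf(\R)$ with $\N(\R)$. Part (1) of the next theorem solves the model completeness problem stated in the introduction of \cite{LS10}. Part (2) answers the questions preceding \cite[Theorem B]{LS11}.

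\begin{thmB}
\begin{enumerate}
\item Every set definable in $\Pf(\R)$ is nested sub-pfaffian over $\R$. In particular, $\N(\R)$ is model complete.
\item Every $T^\infty$-limit over $\Pf(\R)$ is nested sub-pfaffian over $\R$. The structures $\N(\R)$, $\Pf(\R)$, $T^\infty(\R)$ and $T^\infty(T^\infty(\R))$ are interdefinable.
\end{enumerate}
\end{thmB}

Theorem A cannot be reduced to the case of definable families: Proposition \ref{gamma} gives a negative answer to the question, raised in \cite[Section 1]{LS11}, whether the family of all Rolle leaves of a nested distribution is definable in $\Pf(\R)$. We do not address the other question in the introduction of \cite{LS10}, the model completeness of the reduct generated by pfaffian functions alone.

No form of Haefliger's theorem is used. Section \ref{limits} treats limits of sub-pfaffian sets by induction on the length of the distribution. Section \ref{iterated} deduces Theorem A by a version of Wilkie's method \cite{W}. In Section \ref{approx} we show that, at a generic point, every function definable in $\N(\R)$ solves a nested system over $\R$ and can be approximated arbitrarily well by sub-pfaffian functions. A good approximation is the axis of a thin tube in which the solution is a Rolle leaf. This gives Theorem B in Section \ref{proofB}.

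\section{The definitions}\label{defs}

``Definable'' without qualification means definable in $\R$ with real parameters. We use the maximum norm, put $I:=(-1,1)$, and write $\Pi_n$ for the projection on the first $n$ coordinates. Bounded sets \emph{converge} if their closures converge in the Hausdorff metric, the empty set being an isolated point.

We follow \cite{LS10}. A \textbf{nested distribution} of \textbf{length} $k$ on a $C^2$-manifold $M$ is a tuple $d=(d_0,\dots,d_k)$ of $C^1$-subbundles $TM=d_0\supset\dots\supset d_k$, each of codimension one in the preceding one. A leaf $L$ of a hyperplane field on a manifold $V$ is \textbf{Rolle} if it is a closed submanifold of $V$ and every $C^1$-curve in $V$ with both endpoints on $L$ is somewhere tangent to the field. A set $W$ is a \textbf{Rolle leaf of $d$} if there is a chain $M=W_0\supset\dots\supset W_k=W$ in which $W_j$ is a Rolle leaf of the restriction of $d_j$ to $W_{j-1}$. It is a Rolle leaf \textbf{over $\R$} if $M$ and $d$ are definable. The structure $\Pf(\R)$ is the smallest expansion of $\R$ that defines the Rolle leaves of all its nonsingular $1$-forms of class $C^1$ on open sets. It is o-minimal, and $\Pf(\Pf(\R))=\Pf(\R)$ \cite{S}.

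We need the following results of Khovanskii theory, from \cite[Sections 2 and 3]{LS10} and, for (4), \cite[Lemma 2.1]{LS11}. They hold for every $\R$. Maps are reduced to coordinate projections by passing to their graphs.

\begin{fact}\label{kh}
Let $d$ be a definable nested distribution of length $k$ on $M$, let $A\subseteq M$ be definable, and let $W$ range over the Rolle leaves of $d$.
\begin{enumerate}
\item Each $W$ is definable in $\Pf(\R)$.
\item If $B$ ranges over a definable family, the number of components of $B\cap W$ is bounded independently of $B$ and $W$.
\item Given finitely many definable maps on $A$, there is a finite partition of $A$ into $C^2$-cells $N$ such that each $d_j\cap TN$ has constant dimension, and the maps are $C^2$ on $N$ and have constant rank on each $d_j\cap TN$. After deleting repetitions, the $d_j\cap TN$ form a nested distribution $d^N$ of length at most $k$, and the components of $N\cap W$ are Rolle leaves of $d^N$.
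\item Given a definable $\pi:A\to\RR^n$, there are finitely many cells $N\subseteq A$ with the properties in (3) such that $\dd\pi$ is injective on each $d_k\cap TN$ and, for all $W$ and $y$, every component of $A\cap W\cap\pi^{-1}(y)$ meets one of these cells.
\end{enumerate}
\end{fact}

A set is (nested) \textbf{sub-pfaffian} over $\R$ if it is a finite union of images of Rolle leaves over $\R$ under definable maps. By Fact \ref{kh}(3), this agrees with the definition in \cite{LS10}.

A \textbf{format} is a finite list of triples $(d,\gamma,\xi)$, where $d$ is a definable nested distribution on some $M$, and $\gamma:M\to\RR^l$ and $\xi:M\to\RR^n$ are definable. Its \textbf{length} is the largest length of the $d$'s. A set \textbf{has} this format if it is a union of sets
\[
\xi(V),\qquad V=W\cap\gamma^{-1}(c),
\]
at most one for each entry of the list, with $W$ a Rolle leaf of $d$ and $c\in\RR^l$. A construction is \textbf{uniform} if the format of its output depends only on the formats of its inputs.

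\begin{rmks}
(1) The product of Rolle leaves of $d$ and $d'$ on cells is a Rolle leaf of $(d_0\times d'_0,\dots,d_k\times d'_0,\dots,d_k\times d'_{k'})$. Together with Fact \ref{kh}, this shows that the following are uniform operations on sub-pfaffian sets: finite unions, products and intersections, images and preimages under definable maps, taking a fiber, and intersecting with a member of a definable family. Images and the last operation do not increase the length.

(2) Call a triple \textbf{regular} if $M$ is a cell, $\gamma$ and $\xi$ are $C^2$, $\gamma$ has constant rank on each $d_j$, and $\dd(\gamma,\xi)$ is injective on $d_k$. Then $V$ is a closed submanifold of $M$ tangent to $d_k\cap\ker\dd\gamma$, and $\xi$ is an immersion on $V$. By Fact \ref{kh}(4) with $\pi=(\gamma,\xi)$, every format can be replaced by one of no greater length consisting of regular triples. The new leaves are components of sets $N\cap W$, so they do not depend on $c$. In particular, the number of components of a set is bounded in terms of its format.

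(3) A cell $M$ has a definable \textbf{carpeting function}, that is, a continuous $\phi:M\to(0,1]$ such that $\{\phi\ge\epsilon\}$ is compact for all $\epsilon>0$.

(4) A $T^\infty$-limit is the limit of a bounded sequence $W_\iota\cap B_\iota$, where the $W_\iota$ are Rolle leaves of one definable nested distribution and the $B_\iota$ belong to one definable family. It is therefore covered by Theorem A(1).
\end{rmks}

Our criterion for the Rolle property is Khovanskii's \cite{Kh}.

\begin{lemma}\label{separate}
Let $\omega$ be a nonsingular $1$-form of class $C^1$ on a manifold $V$, and let $L$ be a closed, connected, embedded integral manifold of $\ker\omega$. Assume that $V$ is an open cell, or that $V$ is the product of a manifold with an open interval and $L$ is the graph of a continuous function on that manifold. Then $L$ is a Rolle leaf.
\end{lemma}

\begin{proof}
In both cases $V\setminus L$ is the disjoint union of two open sets with boundary $L$; the first case is the Jordan--Brouwer theorem. Since $L$ is connected, $\omega$ is positive along $L$ on the vectors pointing into one fixed side. On a curve nowhere tangent to $\ker\omega$, the form $\omega$ has constant sign. Such a curve always crosses $L$ in the same direction, so it meets $L$ at most once.
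\end{proof}

\section{Towards the proof of Theorem A}\label{limits}

\begin{prop}\label{hausdorff}
Let $X_\iota\subseteq\RR^n$ be uniformly bounded sets of a common format and of dimension at most $r$, converging to $K$. Then $K$ is definable in $\Pf(\R)$ and $\dim K\le r$.
\end{prop}

For the proof, which occupies this section, we may assume that $\R=\Pf(\R)$. We pass to subsequences without comment. We use induction on the length $k$ of the format and, for fixed $k$, on $r$. For $k=0$ this is the theorem on Hausdorff limits of definable families \cite[Section 3]{D2}, \cite{LS04}. For $r=0$ the cardinality of $X_\iota$ is bounded, so $K$ is finite. Let therefore $k,r\ge1$, and assume the proposition for all lexicographically smaller pairs $(k,r)$.

If $\epsilon_\iota\to0$ exceeds the Hausdorff distance between $\cl X_\iota$ and $K$, then for every closed set $C$,
\begin{equation}\label{cut}
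K\cap C=\lim_\iota\{x\in X_\iota:\ \dist(x,C)\le\epsilon_\iota\}.
\end{equation}

It suffices to treat the case $X_\iota=\xi(V_\iota)$, where $V_\iota=W_\iota\cap\gamma^{-1}(c_\iota)$ has dimension $r$ and $(d,\gamma,\xi)$ is regular of length $k$. We may moreover pass to the cells of any definable partition of $M$, refined as in Fact \ref{kh}(3). Indeed, this cuts $V_\iota$ into boundedly many pieces, each of which is either open in $V_\iota$ or covered by the inductive hypothesis. After permuting coordinates, we may thus assume that $\xi$ is bounded on $M$ and that, at every $b\in M$, the space $\dd\xi(d_k\cap\ker\dd\gamma)$ is the graph of a linear map $\lambda(b):\RR^r\to\RR^{n-r}$ with entries in $[-1,1]$. We call such a sequence \textbf{prepared}.

The next lemma is a variant of \cite[Lemmas 1.4 and 1.5]{LS10}.

\begin{lemma}\label{local}
For a prepared sequence there is a closed definable set $E$ with $\dim E<r$ and the following property. Near each $p\in K\setminus E$, the set $K$ is a finite union of graphs of maps $g:B\to\RR^{n-r}$, where $B\subseteq\RR^r$ is an open box. Each $g$ is a uniform limit of $C^1$-maps $g_\iota$ whose graphs are images of open subsets of $V_\iota$. All these graphs can be taken in any given neighborhood of $p$.
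\end{lemma}

\begin{proof}
Let $\phi$ be a carpeting function on $M$. Choose $\delta_\iota>0$ such that $\xi(V_\iota\cap\{\phi>\delta_\iota\})$ is $1/\iota$-dense in $X_\iota$ and $V_\iota\cap\{\phi=\delta_\iota\}$ has dimension less than $r$. By the inductive hypothesis, $E:=\lim\xi(V_\iota\cap\{\phi=\delta_\iota\})$ is definable of dimension less than $r$.

Let $Q=B\times B'$ be a box centered at $p$, with radii $\rho$ and $(2r+2)\rho$, whose closure misses $E$. Let $\iota$ be large, and let $b\in V_\iota$ satisfy $\phi(b)>\delta_\iota$ and $|\xi(b)-p|<\rho$. Starting at $b$, lift the segments in $B$ issuing from $\Pi_r\xi(b)$ along the local diffeomorphism $\Pi_r\circ\xi:V_\iota\to\RR^r$. By the bound on $\lambda$, the lifts stay in $\xi^{-1}(Q)$. So they never reach $\{\phi=\delta_\iota\}$, stay in a compact subset of $V_\iota$, and exist to the end. They form a continuous section over $B$. Its image is a component of $V_\iota\cap\xi^{-1}(Q)$, and $\xi$ maps it onto the graph of an $r$-Lipschitz map. The number of these components is bounded by Fact \ref{kh}(2), so the Arzel\`a--Ascoli theorem finishes the proof.
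\end{proof}

\begin{lemma}\label{cover}
$K$ is contained in a definable set of dimension at most $r$.
\end{lemma}

\begin{proof}
It suffices to prove this for each coordinate projection of $K$ to $\RR^{r+1}$. So we may assume that $n=r+1$ and that the sequence is prepared.

Let $W'_\iota\supset W_\iota$ be the leaf of $d_{k-1}$ in the chain defining $W_\iota$. The sets $(\xi,\lambda)(W'_\iota\cap\gamma^{-1}(c_\iota))$ are uniformly bounded, have a format of length $k-1$, and have dimension at most $r+1$. By the inductive hypothesis, their limit $G\subseteq\RR^{r+1}\times\RR^r$ is definable and $\dim G\le r+1$. Decompose $\RR^{r+1}$ into cells such that, over each open cell $U$, the set $G$ is a finite union of graphs of $C^1$-maps $e_i:U\to\RR^r$. It suffices to cover each $K\cap U$.

Restrict to $\xi^{-1}(U)$, and partition this set according to which $e_i(\xi(b))$ is nearest to $\lambda(b)$. Treating each part separately, we may assume that, for a single $e=e_i$ and every compact $Q\subseteq U$,
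\[
\sup\{|\lambda(b)-e(\xi(b))|:\ b\in V_\iota,\ \xi(b)\in Q\}\longrightarrow0.
\]
Apply Lemma \ref{local}. Near a point of $(K\cap U)\setminus E$, the maps $g$ it provides are $C^1$ and satisfy $\nabla g=e(x,g)$. Two solutions on a box are equal or have disjoint graphs. Hence, for every open cell $U'\subseteq U\setminus E$, the set $K\cap U'$ is a closed, embedded integral manifold of $\ker(\dd y-e\cdot\dd x)$ in $U'$.

Exhaust $U'$ by an increasing definable family of compact sets $C$. By \eqref{cut} and Fact \ref{kh}(2), the number of components of $K\cap C$ is bounded. So $K\cap U'$ has finitely many components. Each is a Rolle leaf by Lemma \ref{separate}, and hence is definable of dimension $r$. A cell decomposition of $U\setminus E$ now gives the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{hausdorff}]
Assume that the sequence is prepared, and let $Z\supseteq K$ be a closed definable set of dimension at most $r$. Choose a closed definable $Z'\supseteq E$ of dimension less than $r$ such that $Z\setminus Z'$ is empty or an $r$-dimensional manifold. By Lemma \ref{local} and invariance of domain, $K\setminus Z'$ is open and closed in $Z\setminus Z'$, so it is definable.

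If $Z'\neq\emptyset$, let $\sigma$ be a definable map sending each point of $\RR^n$ to a nearest point of $Z'$. By \eqref{cut},
\[
K\cap Z'=\lim_\iota\sigma\big(\{x\in X_\iota:\ \dist(x,Z')\le\epsilon_\iota\}\big).
\]
These sets have a common format of length at most $k$, and they have dimension less than $r$. So $K\cap Z'$ is definable as well.
\end{proof}

\section{Iterated limits and proof of Theorem A}\label{iterated}

From now on we write $\N:=\N(\R)$; this structure is o-minimal by Fact \ref{kh}(1). The argument of this section follows the pattern of \cite{W,LR,S} and \cite[Section 3]{LS11}. We give it in full because we need a specific kind of limit, as well as uniformity in the leaves; for related uniformity results see \cite{F}.

For a bounded sub-pfaffian set $X\subseteq\RR^n\times(0,1)^l$ with fibers $X_t\subseteq\RR^n$, put
\[
\lim X:=\lim_{t_1\to0}\cdots\lim_{t_l\to0}\cl X_t.
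\]
We call $\lim X$ a \textbf{limit set}. By o-minimality the limits exist and are definable in $\N$. ``For small $t$'' means for all small $t_1$, for all small $t_2$ depending on $t_1$, and so on. If $\dim X_t\le r$ for small $t$, then $\dim\lim X\le r$, by the frontier inequality.

A \textbf{$\Lambda$-set} is a set
\[
Y=\{x\in\RR^n:\ (x,s)\in K\text{ for some }s>0\},
\]
where $K=\lim X\subseteq\RR^{n+1}$ is a limit set. The format of $K$, or of $Y$, consists of $l$ and the format of $X$.

\begin{lemma}\label{lambda}
The following hold uniformly.
\begin{enumerate}
\item Limit sets and bounded sub-pfaffian sets are $\Lambda$-sets. The $\Lambda$-sets are closed under finite unions, intersections and products, and under permutations and projections of coordinates.
\item The fibers of a $\Lambda$-set have boundedly many components.
\item If $Y\subseteq\RR^n$ is a $\Lambda$-set, then $\cl Y$ is a limit set. Moreover, there is a limit set $\lim Z$ with $\bd Y\subseteq\lim Z\subseteq\cl Y$ and $\dim Z_t<n$ for small $t$.
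\end{enumerate}
\end{lemma}

\begin{proof}
(1) Adding dummy variables, we may use the same $l$ for finitely many limit sets. So limit sets are closed under unions, products and continuous semialgebraic images. They are closed under intersections because
\[
\lim X\cap\lim X'=\lim_{s\to0}\lim_t\{x\in X_t:\ |x-x'|<s\text{ for some }x'\in X'_t\}.
\]
The closure properties of $\Lambda$-sets follow, using $\min(s,s')$ as the last coordinate for products and intersections. A limit set $K$ is the $\Lambda$-set given by $K\times\{1\}$. For a regular triple, a bounded set $\xi(V)$ is the $\Lambda$-set given by $\cl\big((\xi,\phi)(V)\big)$, where $\phi$ is a carpeting function.

(2) By the proof of (1), the fibers are increasing unions of limit sets of a common format. Hausdorff limits and increasing unions preserve a bound on the number of components.

(3) Let $Y$ be given by $\lim X$, and put
\[
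X'_{s,t}:=\{x:\ (x,s')\in X_t\text{ for some }s'>s\}.
\]
The compact sets $Y_s:=\lim_tX'_{s,t}$ increase to $Y$ as $s\to0$, so $\cl Y=\lim X'$. A ball around a point of $\bd Y$ contains a point of $Y$ and a point outside $Y$. For small $p=(s,t)$, it therefore meets both $X'_p$ and its complement. Hence $\bd Y\subseteq\lim_p\bd X'_p$.

Regard $p$ as part of the parameter $c$, and write $X'_p=\bigcup_i\xi_i(V_{i,p})$ using regular triples and leaves independent of $p$. The nonempty $V_{i,p}$ have a dimension $r_i\le n$ independent of $p$. With carpeting functions $\phi_i$, put
\[
Z_{p,u}:=\bigcup_{r_i<n}\xi_i(V_{i,p})\ \cup\bigcup_{r_i=n}\xi_i\big(V_{i,p}\cap\{\phi_i=u\}\big).
\]
For each $p$ and all small $u$, this set has dimension less than $n$. It remains to check that $\bd X'_p\subseteq\lim_uZ_{p,u}$. A point $x\in\bd X'_p$ lies in some $\cl\xi_i(V_{i,p})$, and we may assume $r_i=n$. Then $\xi_i(V_{i,p})$ is open, so it does not contain $x$. By curve selection, there is a curve in $V_{i,p}$ along which $\xi_i\to x$. Necessarily $\phi_i\to0$ along this curve, so $x\in\lim_uZ_{p,u}$.
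\end{proof}

\begin{prop}\label{complement}
If $Y\subseteq I^n$ is a $\Lambda$-set, then so is $I^n\setminus Y$, uniformly.
\end{prop}

\begin{proof}
We prove this by induction on $n$, together with the following uniform statement.

\smallskip
$(*)_n$ \emph{A $\Lambda$-set in $I^n$ of dimension less than $n$ is a finite union of $\Lambda$-sets, on each of which some coordinate projection to $I^{n-1}$ is injective.}
\smallskip

The case $n=0$ is trivial. Let $Z\subseteq I^{n+1}$ be a $\Lambda$-set with $\dim Z\le n$, and let $\nu$ bound the number of components of its fibers over $I^n$. The sets $E_j:=\{x\in I^n:\ |Z_x|\ge j\}$ are $\Lambda$-sets, and $E:=E_{\nu+1}$ has dimension less than $n$. For $0\le j\le\nu$, the set $E_j\setminus E_{j+1}$ is a $\Lambda$-set by the inductive hypothesis. Over it, the graphs of the $j$ functions listing $Z_x$ in increasing order, and the $j+1$ bands they delimit, are existentially defined from $Z$. So they are $\Lambda$-sets. These graphs, and $(*)_n$ applied to $E$, give $(*)_{n+1}$.

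Now let $Y\subseteq I^{n+1}$ be a $\Lambda$-set. By Lemma \ref{lambda}(3), we can choose $Z$ to contain $I^{n+1}\cap\bd Y$. If $S$ is one of the graphs or bands, each $S_x$ is contained in $Y_x$ or disjoint from it. Thus
\[
S\setminus Y=S\cap\big((I^n\setminus\Pi_n(S\cap Y))\times I\big)
\]
is a $\Lambda$-set. By $(*)_n$, the remaining part $E\times I$ is a finite union of $\Lambda$-sets $S$ on which a coordinate projection $\Pi$ to $I^n$ is injective. For these, $S\setminus Y=S\cap\Pi^{-1}(I^n\setminus\Pi(S\cap Y))$ is a $\Lambda$-set too.
\end{proof}

Let $\tau:\RR\to I$ be a semialgebraic homeomorphism, acting coordinatewise on $\RR^n$. Induction on formulas gives:

\begin{cor}\label{formulas}
If $X$ is defined from sub-pfaffian sets by a first-order formula, then $\tau(X)$ is a $\Lambda$-set. Its format depends only on the formula and on the formats of these sets. In particular, $\tau(X)$ is a $\Lambda$-set whenever $X$ is definable in $\N$. \qed
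\end{cor}

\begin{proof}[Proof of Theorem A]
We may assume that $\R=\Pf(\R)$ and, applying $\tau$, that the $X_\iota\subseteq I^n$ are $\Lambda$-sets of a common format.

(1) By Lemma \ref{lambda}(3), $\cl X_\iota$ is within $1/\iota$ of a sub-pfaffian set whose format does not depend on $\iota$. So $K$ is definable by Proposition \ref{hausdorff}. Suppose that $\dim X_\iota\le r$ along a subsequence, and let $\Pi$ be a coordinate projection to $\RR^{r+1}$. Then $\Pi(X_\iota)$ lies in its own boundary. By Lemma \ref{lambda}(3), it lies in the $1/\iota$-neighborhood of a sub-pfaffian set of dimension at most $r$; these sets are uniformly bounded and have a common format. Proposition \ref{hausdorff} gives $\dim\Pi(K)\le r$. As $\Pi$ was arbitrary, $\dim K\le r$.

(2) We use induction on $n$. Along a subsequence, $\bd X_\iota$ converges to a set $Z$, which by (1) is definable and of dimension less than $n$. The set $X\setminus Z$ is open and closed in $\RR^n\setminus Z$, so it is definable. The set $Z$ is a finite union of cells $C$ that project injectively to $\RR^{n-1}$. The inductive hypothesis, applied to the projections of $X_\iota\cap C$, shows that each $X\cap C$ is definable.
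\end{proof}

\section{Towards the proof of Theorem B}\label{approx}

\subsection*{Generic points}
Let $\UU$ be a sufficiently saturated elementary extension of $\N$. We interpret $\N$-definable sets and maps in $\UU$ without changing notation. A point $a\in\UU^r$ is \textbf{generic} if it lies in no $\N$-definable subset of $\RR^r$ with empty interior. Let $D(a)$ be the definable closure of $\RR$ and $a$ in $\UU$. For generic $a$, this is the field of germs at $a$ of $\N$-definable functions, and it carries the derivations $\partial_1,\dots,\partial_r$.

We call $t$ \textbf{infinitesimal over $a$} if $0<t<\epsilon$ for every positive $\epsilon\in D(a)$. If $a$ is generic, so is $(a,t)$. An $\N$-definable condition true at $(a,t)$ then holds on a set $\{(x,s):x\in C,\ 0<s<t_0(x)\}$, where $C\ni a$ is an open $\N$-definable cell and $t_0>0$ is continuous. For $g\in D(a,t)$ we write $g':=\partial g/\partial t$ and
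\[
\lim g:=\lim_{s\to0^+}g(a,s)\in D(a)\cup\{\pm\infty\}.
\]
If $\lim g$ is finite, then
\begin{equation}\label{deriv}
\lim\partial_ig=\partial_i\lim g\qquad(i=1,\dots,r).
\end{equation}
Indeed, by cell decomposition, $g$ and $\partial_ig$ converge locally uniformly on some open cell containing $a$, the latter possibly to $\pm\infty$, and the mean value theorem applies. This uses only o-minimality, so it also holds with $\R$ in place of $\N$.

For generic $a$, let $P(a)\subseteq D(a)$ be the union of all finite fibers $X_a$, where $X\subseteq\RR^{r+1}$ is sub-pfaffian. Note that $P(a)\subseteq P(a,t)$.

\begin{lemma}\label{chart}
Let $a\in\UU^r$ be generic and $h\in P(a)^p$. There are a Rolle leaf $W$ of a definable nested distribution $d$ of length $k$ on a cell $M$, definable $C^2$-maps $\xi:M\to\RR^r$ and $\eta:M\to\RR^p$, and a point $b\in W$ with coordinates in $D(a)$, such that $\dd\xi$ is everywhere an isomorphism on $d_k$ and $(\xi,\eta)(b)=(a,h)$. Consequently, $P(a)$ is closed under definable functions and under the $\partial_i$.
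\end{lemma}

We call these data a \textbf{chart} for $h$ at $a$.

\begin{proof}
Taking fiber products, we find a sub-pfaffian $X$ with $X_a$ finite and $h\in X_a$. By Fact \ref{kh}(4), $(a,h)=(\xi,\eta)(b)$ for a point $b$ of a leaf $W$ that $(\xi,\eta)$ immerses in $X$, and we may take $\xi$ of constant rank on $d_k$. This rank is $r$ because $a$ is generic. Then $\dim W=r$ because $X_a$ is finite.

The set $W\cap\xi^{-1}(a)$ is finite, so every definable function of $b$ lies in $P(a)$. This includes $\partial_ih$, since $\partial_ib$ is the vector of $d_k(b)$ that $\dd\xi$ maps to the $i$-th unit vector.
\end{proof}

\subsection*{Approximation}

\begin{lemma}\label{onelimit}
Let $a$ be generic, let $t$ be infinitesimal over $a$, and let $g\in P(a,t)$ have a finite limit $h$. For every positive $\epsilon\in P(a)$, there is a $z\in P(a)$ with $|z-h|<\epsilon$.
\end{lemma}

\begin{proof}
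Dividing by $\epsilon$, we may assume that $\epsilon=1$. We first find $\theta\in P(a,t)$ with
\begin{equation}\label{theta}
\theta>0,\qquad\lim\theta=0,\qquad|g'|\le\theta'.
\end{equation}
If $g'=0$, take $\theta=t$. Otherwise, put $v_i:=\partial_ig'/g'\in P(a,t)$ for $i=1,\dots,r$.

\emph{Case 1: $\lim|v_i|=\infty$ for some $i$.} Put $\theta:=1/|v_i|$ and $\delta:=g-h$. Both $\delta$ and $\partial_i\delta$ tend to $0$, by \eqref{deriv}. Cauchy's mean value theorem gives $\partial_i\delta/\delta=v_i(a,s)$ for some $s\in(0,t)$. Since $|v_i(a,\cdot)|$ is decreasing near $0$, we get $|\delta|\le|\partial_i\delta|\,\theta$. Thus $\lim\delta/\theta=0$. The limit of $g'/\theta'$ exists in the extended sense, so it is $0$ by l'H\^opital's rule. As $\theta'>0$, \eqref{theta} follows.

\emph{Case 2: all $v_i$ have finite limits.} Choose an open $\N$-definable cell $C\ni a$ and continuous positive $\N$-definable functions $t_0$ and $c$ on $C$ such that, for $x\in C$ and $0<s<t_0(x)$:
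\begin{itemize}
\item $g$ is $C^2$ at $(x,s)$, with $g'\ne0$ and $|\partial_ig'|\le c(x)|g'|$ for all $i$;
\item $g(x,s)$ lies in a finite fiber $X_{x,s}$ of a fixed sub-pfaffian set $X$;
\item $g(x,s)\to h(x)$ as $s\to0$.
\end{itemize}
Fix a real point $a_0\in C$. For real $x\in C$, integrating the differential of $\log|g'(\cdot,s)|$ along a path from $a_0$ to $x$ shows that $g'(x,s)/g'(a_0,s)$ is bounded as $s\to0$. This is a first-order property of $x$, so it holds for $x=a$. Put
\[
\theta:=|g(a_0,t)-h(a_0)|^{1/2}.
\]
Since $a_0$ and $h(a_0)$ are real, $\theta\in P(a,t)$. We have $\lim\theta=0$ and $\theta'=|g'(a_0,t)|/(2\theta)$. So $\lim g'/\theta'=0$, and \eqref{theta} holds.

Now take a chart for $(g,\theta)$ at $(a,t)$, and write $\xi=(\xi_x,\xi_t)$ and $\eta=(\eta_g,\eta_\theta)$. Let $\zeta$ be the definable vector field in $d_k$ with $\dd\xi(\zeta)=\partial/\partial t$. The definable set
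\[
A:=\{\xi_t>0,\ \eta_\theta<1,\ |\zeta\eta_g|\le\zeta\eta_\theta\}\subseteq M
\]
contains $b$. Let $\Gamma$ be the definably connected component of $A\cap W\cap\xi_x^{-1}(a)$ containing $b$. As $\xi_t$ is a local coordinate on the curve $W\cap\xi_x^{-1}(a)$, it maps $\Gamma$ homeomorphically onto an interval. This interval is definable over $D(a)$ and contains $t$, so its left endpoint is $0$. On it, $\eta_g$ and $\eta_\theta$ become functions whose germs at $0$ are $g$ and $\theta$. The inequalities defining $A$ therefore give
\[
|\eta_g-h|\le\eta_\theta<1\quad\text{on all of }\Gamma.
\]
Apply Fact \ref{kh}(4) to $A$ and $\xi_x$. Its conclusion is first-order in $\N$, so $\Gamma$ contains a point $b_0$ of a cell $N$ for which $N\cap W\cap\xi_x^{-1}(a)$ is finite. Then $z:=\eta_g(b_0)$ belongs to $P(a)$.
\end{proof}

The next proposition replaces iterated limits by a single one. For classical pfaffian functions, Gabrielov \cite{G} describes the definable sets by one-parameter limits.

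\begin{prop}\label{dense}
Let $a\in\UU^r$ be generic and let $t$ be infinitesimal over $a$.
\begin{enumerate}
\item Every $h\in D(a)$ is the limit of some $g\in P(a,t)$.
\item $P(a)$ is dense in $D(a)$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) Applying $\tau$, we may assume that $(a,h)\in I^{r+1}$. This point lies on an $\N$-definable graph in $I^{r+1}$, which is contained in its own boundary. By Corollary \ref{formulas} and Lemma \ref{lambda}(3), $(a,h)$ lies in a limit set $\lim Z$, where $Z\subseteq\RR^{r+1}\times(0,1)^l$ and the fibers of $Z$ have dimension at most $r$ for small parameters. Put $t_1:=t$, and choose $t_{j+1}$ infinitesimal over $a_j:=(a,t_1,\dots,t_j)$, for $j=1,\dots,l-1$.

Each $a_j$ is generic. Recall that $\cl(S)_a=\cl(S_a)$ whenever $a$ is generic over the parameters of a definable set $S$ \cite[Chapter 4]{D1}. So each of the $l$ limits commutes with taking the fiber over $a$. By curve selection, we obtain $h_0=h$ and $h_j\in D(a_j)$ such that $h_{j-1}=\lim_{t_j}h_j$ and $(a,h_l,t_1,\dots,t_l)\in Z$. The fiber of $Z$ over $a_l$ is finite, so $g_l:=h_l\in P(a_l)$.

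Suppose that $j\ge1$ and that $g_{j+1}\in P(a_{j+1})$ has limit $h_j$. Lemma \ref{onelimit}, applied at $a_j$ with $\epsilon=t_j$, gives $g_j\in P(a_j)$ with $|g_j-h_j|<t_j$. Then $g_j$ has limit $h_{j-1}$. After $l-1$ steps we reach $g:=g_1$.

(2) Let $\epsilon\in D(a)$ be positive. By (1) and Lemma \ref{onelimit}, there is a $w\in P(a)$ with $|w-1/\epsilon|<1$. Then $1/(w+1)\in P(a)$ lies in $(0,\epsilon)$. Now apply (1) and Lemma \ref{onelimit} again.
\end{proof}

\subsection*{Differential equations for limits}
The following proposition is close to \cite[Proposition 7.1]{LS10}, which is proved by blowing up in jet spaces. We need control of the auxiliary coordinates, and we argue instead with the residue field of a convex subring, in the spirit of \cite{DL}.

\begin{prop}\label{flag}
Let $a\in\UU^r$ be generic and $h\in D(a)$. There are a definable open set $U\subseteq\RR^r\times\RR^q$, definable $1$-forms $\omega_1,\dots,\omega_q$ of class $C^2$ on $U$, an open $\N$-definable set $C\ni a$ and an $\N$-definable $C^1$-map $f:C\to\RR^q$ such that:
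\begin{enumerate}
\item[(i)] $\dd x_1,\dots,\dd x_r,\omega_1,\dots,\omega_q$ are independent at every point of $U$;
\item[(ii)] $\ker\omega_1\cap\dots\cap\ker\omega_j$ is integrable for each $j$;
\item[(iii)] the graph of $f$ lies in $U$, and every $\omega_j$ vanishes on its tangent spaces;
\item[(iv)] $h=\psi(a,f(a))$ for some definable function $\psi$.
\end{enumerate}
\end{prop}

\begin{proof}
Write $h=\lim g$ with $g\in P(a,t)$, and take a chart for $g$ at $(a,t)$. By Fact \ref{kh}(3), we may shrink $M$ so that it has the least dimension among definable sets containing $b$. We may then assume that $M$ is open in $\RR^m$, where $m=k+r+1$, and that $b$ is generic for $\R$.

Let $F\subseteq D(a,t)$ be the field of germs at $b$ of definable functions, and let $\Omega$ be the $F$-space of germs of definable $1$-forms. For $j\le k$, let $\Omega_j\subseteq\Omega$ be the annihilator of $d_j$, and put $\Omega_{k+1}:=\Omega_k+F\,\dd t$. Then $\dim\Omega_j=j$, and $\Omega_{k+1}$ has codimension $r$. Since the generic point $b$ lies on the integral manifold $W_j$ of $d_j$, we have
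\begin{equation}\label{frob}
\dd\Omega_j\subseteq\Omega_j\wedge\Omega
\end{equation}
for $j\le k$, and hence also for $j=k+1$.

\emph{The residue field.} Let $O$ be the valuation ring of all $u\in F$ with finite limit $\bar u:=\lim u$. Put $\bar F:=\{\bar u:u\in O\}\subseteq D(a)$. A closed definable set containing a tuple $u$ from $O$ also contains $\bar u$. So $\bar F$ contains at most $m$ elements that are independent for $\R$. Extend $a$ to a maximal such tuple $\bar c=(a,f(a))\in\bar F^{r+q}$, with $c\in O^{r+q}$ and $f$ definable in $\N$. Every definable function $\psi$ is continuous at $\bar c$, so $\psi(\bar c)=\overline{\psi(c)}\in\bar F$. Thus $\bar F$ is the field of germs at $\bar c$ of definable functions. Since $h\in\bar F$, this gives (iv).

Let $\bar\Omega$ be the $\bar F$-space of germs of definable $1$-forms at $\bar c$, and let $\Omega_O\subseteq\Omega$ be the $O$-module generated by $\dd O$. We claim that
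\[
\red\Big(\sum u_i\,\dd w_i\Big):=\sum\bar u_i\,\dd\bar w_i\qquad(u_i,w_i\in O)
\]
is a well-defined map $\Omega_O\to\bar\Omega$; it is then clearly surjective. Suppose that $\sum u_i\,\dd w_i=0$ on a definable open set $B\ni b$ on which $\Phi:=(u,w)$ is $C^1$. The point $\bar\Phi$ lies in $\cl\Phi(B)$. By definable choice in $\R$, there is a definable map $\beta$ such that $\beta(\bar c,s)\in B$ and $|\Phi(\beta(\bar c,s))-\bar\Phi|<s$ for all $s>0$. Pull the identity back by $\beta(\cdot,s)$ and let $s\to0$. By \eqref{deriv}, applied in $\R$ at $\bar c$, we get $\sum\bar u_i\,\dd\bar w_i=0$. This proves the claim.

Put $\bar\Omega_j:=\red(\Omega_j\cap\Omega_O)$. These form an increasing chain of subspaces of $\bar\Omega$, with $\bar\Omega_0=0$.

\emph{Dimensions.} Among any $e+1$ vectors of an $e$-dimensional $F$-space, one is an $O$-linear combination of the others: divide a linear relation by its coefficient of largest absolute value. Applying this to $\Omega_{j+1}/\Omega_j$ and to $\Omega/\Omega_{k+1}$ gives
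\begin{equation}\label{dims}
\dim\bar\Omega_{j+1}/\bar\Omega_j\le1,\qquad\dim\bar\Omega/\bar\Omega_{k+1}\le r.
\end{equation}

\emph{Integrability.} Let $\omega=\sum u_i\,\dd w_i\in\Omega_j$, with $u_i,w_i\in O$. The $O$-module generated by the $\dd u_i$ and $\dd w_i$ has a finitely generated, torsion-free, hence free image in $\Omega/\Omega_j$. Lift a basis of this image to $\alpha_1,\dots,\alpha_p\in\Omega_O$; these forms are $F$-independent modulo $\Omega_j$. Modulo $\Omega_j\cap\Omega_O$, write
\[
\dd u_i\equiv\sum_\mu A_{i\mu}\alpha_\mu,\qquad\dd w_i\equiv\sum_\mu B_{i\mu}\alpha_\mu,\qquad A_{i\mu},B_{i\mu}\in O.
\]
By \eqref{frob}, $\sum_i(A_{i\mu}B_{i\nu}-A_{i\nu}B_{i\mu})=0$ for all $\mu$ and $\nu$. Applying $\red$ to the congruences, we conclude that
\[
\dd(\red\omega)=\sum\dd\bar u_i\wedge\dd\bar w_i\in\bar\Omega_j\wedge\bar\Omega.
\]
So each $\bar\Omega_j$ satisfies the Frobenius condition.

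\emph{Tangency.} For $\mu\le r$, the vector $\partial_\mu b$ lies in $d_k(b)\cap\ker\dd t$. So if $\sum u_i\,\dd w_i\in\Omega_{k+1}$ with $u_i,w_i\in O$, then $\sum u_i\,\partial_\mu w_i=0$. By \eqref{deriv}, $\sum\bar u_i\,\partial_\mu\bar w_i=0$. Hence $\bar\Omega_{k+1}$ annihilates the $r$ independent vectors $\partial_\mu(a,f(a))$. Together with \eqref{dims}, this shows that $\dim\bar\Omega_{k+1}=q$, and that $\bar\Omega_{k+1}$ is complementary to the span of the $\dd x_\mu$.

By \eqref{dims}, there is a basis $\omega_1,\dots,\omega_q$ of $\bar\Omega_{k+1}$ each of whose initial segments spans some $\bar\Omega_j$. Statements (i)--(iii) hold at $\bar c$ and $a$. By genericity, they hold on suitable open sets $U\ni\bar c$ and $C\ni a$.
\end{proof}

\section{Proof of Theorem B}\label{proofB}

Let $U$, $\omega_1,\dots,\omega_q$ and $f:C\to\RR^q$ satisfy (i)--(iii) of Proposition \ref{flag}. Write $(x,y)$ for the coordinates on $U$, and let $A_{ji}(x,y)$ be the coefficient of $\dd y_i$ in $\omega_j$. The matrix $A$ is invertible by (i). For $(x,z)\in U$, let $2\rho(x,z)$ be the supremum of all $s\in(0,1]$ such that $|A(x,z)(y-z)|\le s$ implies
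\[
(x,y)\in U\quad\text{and}\quad\|A(x,y)A(x,z)^{-1}-\mathrm{Id}\|\le1/4,
\]
in the operator norm. The function $\rho$ is definable and locally bounded away from $0$. We call $(x,z)\in U$ \textbf{close to $f$} if $x\in C$ and
\[
|A(x,z)(f(x)-z)|<\rho(x,z)/4.
\]
For each $x\in C$, this holds for all $z$ sufficiently near $f(x)$.

\begin{lemma}\label{tube}
If $Z\subseteq U$ is sub-pfaffian and all its points are close to $f$, then the graph of $f$ over $\Pi_r(Z)$ is sub-pfaffian.
\end{lemma}

\begin{proof}
By Fact \ref{kh}(3), we may assume that $Z=(\xi,\zeta)(Y)$, where $Y$ is a Rolle leaf of a definable nested distribution $e=(e_0,\dots,e_l)$ on a cell $N$, and the definable maps $(\xi,\zeta):N\to U$ and $\rho\circ(\xi,\zeta)$ are $C^2$. Define $\Psi:N\times I^q\to U$ by
\[
\Psi(p,v):=\big(x,\ z+\rho(x,z)A(x,z)^{-1}v\big),\qquad(x,z)=(\xi(p),\zeta(p)).
\]
The forms $\Psi^*\omega_j$ are independent on each fiber $\{p\}\times I^q$. Hence the $e_i\times\RR^q$, followed by
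\[
\hat d_j:=(e_l\times\RR^q)\cap\ker\Psi^*\omega_1\cap\dots\cap\ker\Psi^*\omega_j\qquad(j=1,\dots,q),
\]
form a definable nested distribution on $N\times I^q$. The set $V_0:=Y\times I^q$ is a Rolle leaf of its initial part, and each $\hat d_j$ is integrable on $V_0$ by (ii).

For $p\in Y$, define $\sigma(p)=(p,v(p))$ by $\Psi(\sigma(p))=(\xi(p),f(\xi(p)))$. Then $|v(p)|<1/4$. By (iii), $\sigma(Y)$ is a connected $C^1$-manifold tangent to $\hat d_q$.

On a fiber, the forms $\Psi^*\omega_j$ are a common positive multiple of the components of $(\mathrm{Id}+E)\,\dd v$, where $\|E\|\le1/4$. So every vector $w\in\hat d_j$ tangent to a fiber satisfies $|w_{\le j}|\le|w_{>j}|/4$. Starting at $\sigma(p)$, lift the segments from $v(p)_{>j}$ to the points of $I^{q-j}$ to curves in the fiber that are tangent to $\hat d_j$. Along these curves,
\[
|v_{\le j}|<\tfrac14+\tfrac14\cdot\tfrac54<1,
\]
so the lifts exist to the end. By the differentiable dependence of solutions of differential equations on parameters, their endpoints form the graph $V_j$ of a $C^1$-map $Y\times I^{q-j}\to I^j$.

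The manifold $V_j$ is contained in the leaf of $\hat d_j$ on $V_0$ that contains $\sigma(Y)$. It has the same dimension as this leaf and is closed in $V_0$, so it equals the leaf. In particular, $V_j\subseteq V_{j-1}$. In the coordinates $(p,v_j,\dots,v_q)$ on $V_{j-1}$, the set $V_j$ is the graph of $v_j$ as a function of the other coordinates. By Lemma \ref{separate}, $V_j$ is a Rolle leaf in $V_{j-1}$.

Thus $V_q=\sigma(Y)$ is a Rolle leaf over $\R$, and $\Psi(V_q)$ is the graph of $f$ over $\xi(Y)$.
\end{proof}

\begin{prop}\label{mc}
Every set definable in $\N$ is sub-pfaffian.
\end{prop}

\begin{proof}
The case of $\RR^0$ is trivial. Assume the statement for subsets of $\RR^r$. An $\N$-definable subset of $\RR^{r+1}$ lying over a non-open cell $C_0\subseteq\RR^r$ is then sub-pfaffian, since it is recovered from $C_0$ and from its image under a coordinate projection to $\RR^r$ that is injective on $C_0\times\RR$. By cell decomposition, it remains to show that the graph of an $\N$-definable function $h:\RR^r\to\RR$ is sub-pfaffian. By saturation, it suffices to find, for each generic $a\in\UU^r$, an $\N$-definable set $C_a\ni a$ over which this graph is sub-pfaffian. Indeed, finitely many such sets cover $\RR^r$ up to a set with empty interior.

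Apply Proposition \ref{flag} to $h(a)$. By Proposition \ref{dense}(2), there is a $z\in P(a)^q$ such that $(a,z)$ is close to $f$. Choose a sub-pfaffian set $X$ such that $X_a$ has $j<\infty$ points and $z$ is the $i$-th of them in the lexicographic order. Let $C_a$ be the set of all $x\in C$ such that:
\begin{itemize}
\item $h(x)=\psi(x,f(x))$;
\item $X_x$ has exactly $j$ points;
\item $(x,z(x))$ is close to $f$, where $z(x)$ is the $i$-th point of $X_x$.
\end{itemize}
This $\N$-definable set contains $a$, and it is sub-pfaffian by the inductive hypothesis. Therefore
\[
Z:=\{(x,z_i):\ x\in C_a,\ z_1,\dots,z_j\in X_x,\ z_1<_{\rm lex}\dots<_{\rm lex}z_j\}
\]
is sub-pfaffian. It is the graph of $z(\cdot)$ over $C_a$. By Lemma \ref{tube}, the graph of $f$ over $C_a$ is sub-pfaffian, and hence so is that of $h$.
\end{proof}

\begin{proof}[Proof of Theorem B]
(1) By Proposition \ref{mc}, we only need to show that $\N$ defines every Rolle leaf $L$ of an $\N$-definable nonsingular $1$-form $\omega$ of class $C^1$ on an open set. The corresponding step in the analytic case is in \cite{LS10}.

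The graph of the coefficient map of $\omega$ is a finite union of sets $(\xi,\zeta)(Y)$. Here $Y$ is a Rolle leaf of a definable nested distribution $e=(e_0,\dots,e_l)$ on a cell $N$, and $\xi$ and $\zeta$ are definable and $C^2$. The definable form $\tilde\omega:=\sum\zeta_i\,\dd\xi_i$ restricts to $\xi^*\omega$ on $Y$. By Fact \ref{kh}(3) and induction on $\dim N$, we may assume that $\tilde\omega$ vanishes on $e_l$ at every point of $N$ or at none.

In the first case, $Y\cap\xi^{-1}(L)$ is empty or equal to $Y$, because a curve tangent to $\ker\omega$ that meets $L$ stays in $L$. In the second case, $Y\cap\xi^{-1}(L)$ is a closed integral manifold of $e_l\cap\ker\tilde\omega$ in $Y$. It is definable in $\Pf(\R)$, so it has finitely many components. Each component is Rolle, as one sees by mapping curves forward under $\xi$. So in both cases $Y\cap\xi^{-1}(L)$ is a finite union of Rolle leaves over $\R$. Since $L$ is the union of the images of these sets, $L$ is sub-pfaffian.

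(2) The first statement follows from Theorem A and (1). The structure $T^\infty(\R)$ is an o-minimal expansion of $\N(\R)$ \cite[Theorem A]{LS11}. It is generated by the $T^\infty$-limits, since its compact definable sets are finite unions of projections of such limits \cite[proof of Proposition 3.4]{LS11}. So it is interdefinable with $\N(\R)$ and $\Pf(\R)$. Applying this to $\Pf(\R)$ gives the statement about $T^\infty(T^\infty(\R))$.
\end{proof}

We close with the example announced in the introduction. It concerns the real field, so it could also be derived from \cite{LS10}.

\begin{prop}\label{gamma}
Let $\R$ be the real field. There is a definable, integrable nested distribution whose Rolle leaves do not all belong to a single family definable in $\Pf(\R)$.
\end{prop}

\begin{proof}
On $(0,\infty)^3\times\RR$, with coordinates $(\lambda,x,u,y)$, take the nested distribution given successively by
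\[
\dd\lambda,\qquad x\,\dd u-(\lambda-1-x)u\,\dd x,\qquad\dd y-u\,\dd x.
\]
By Lemma \ref{separate}, for each $\lambda>0$ the curve
\[
\Big\{\Big(\lambda,\ x,\ x^{\lambda-1}e^{-x},\ \int_0^xs^{\lambda-1}e^{-s}\,\dd s\Big):\ x>0\Big\}
\]
is a Rolle leaf. Suppose that a family definable in $\Pf(\R)$ contains all these curves. They can be singled out in the family by a first-order condition, namely the formula for $u$, the differential equation for $y$, and $y(0^+)=0$. Letting $x\to\infty$, we find that Euler's function $\Gamma$ on $(0,\infty)$ is definable in $\Pf(\R)$, and hence in $\N$.

Apply Proposition \ref{flag} to $\Gamma(a)$ at a generic $a>0$. By (i) and (iii), the derivative of $f$ at $a$ is algebraic over $\RR(a,f(a))$. So the real closure of this field is closed under differentiation, and by (iv) it contains all derivatives of $\Gamma$ at $a$. It has finite transcendence degree over $\RR$. Hence $\Gamma$ satisfies an algebraic differential equation on an interval, and by analyticity everywhere. This contradicts H\"older's theorem \cite{H}.
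\end{proof}

\end{document}
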